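\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\B{{\mathbb B}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\phi{{\varphi}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Irr{\operatorname{Irr}}
\def\Spec{\operatorname{Spec}}
\def\Mat{\operatorname{Mat}}

\begin{document}

\title[Deformations of unipotent blocks]{Separable deformations of unipotent blocks of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Donald--Flanigan problem for the unipotent blocks of finite reductive groups at odd, very good, non-defining primes (other than $3$ in type ${}^3\mathrm D_4$), with no restriction on the defect groups. The deformations are obtained by perturbing the Frobenius automorphism of the category of Soergel bimodules. For unitary groups, and for symplectic and orthogonal groups over fields of even order, we deduce that the whole group algebra has a separable deformation in every odd non-defining characteristic.
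\end{abstract}

\maketitle

\section{Introduction}\label{SIntro}

In \cite{DF}, Donald and Flanigan proposed a substitute for Maschke's theorem over an algebraically closed field $k$ of characteristic $\ell>0$. A {\em separable deformation} of a finite dimensional $k$-algebra $B$ is a $k[[z]]$-algebra $\tilde B$, free of finite rank, such that $\tilde B/z\tilde B\cong B$ and $\overline{k((z))}\otimes \tilde B$ is semisimple. They conjectured that group algebras of finite groups have such deformations, and proved this for abelian groups. The base is required to have characteristic $\ell$, so the usual lift to characteristic zero is not a solution. Deformations have since been found for groups with cyclic or normal abelian Sylow subgroups \cite{S,GS1}, for dihedral defect groups \cite{ES}, and for the quaternion group \cite{BG}. For symmetric groups and the other classical Weyl groups they come from Hecke algebras \cite{GS2,GGS}. In this article we treat finite reductive groups in non-defining characteristic.

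Let $\G$ be a {\em datum}, by which we mean a based root datum together with an automorphism $\phi$ of finite order. Write $Y$ for its lattice of cocharacters and $(W,S)$ for its Weyl group. For each prime power $q$, the datum determines a connected reductive group over $\F_q$, with group of rational points $\G(q)$. We consider the following hypotheses.
\begin{itemize}
\item[(H1)] The character lattice modulo the root lattice is torsion-free.
\item[(H2)] $\Z_\ell\otimes Y$ is a direct summand of a permutation $\Z_\ell W$-lattice.
\item[(H3)] The prime $\ell$ is odd and good for $\G$, and $\ell\neq 3$ if $\G$ has a component of type ${}^3\mathrm D_4$.
\end{itemize}
The first two hold for adjoint groups when $\ell$ is very good, and for general linear and unitary groups for every $\ell$; see $\S$\ref{SCor}.

\vspace{2mm}
\noindent
{\bf Main Theorem.} {\em
Assume {\rm (H1)--(H3)}, and let $q$ be a prime power not divisible by $\ell$. Every unipotent block $B$ of $k\G(q)$ has a separable deformation $\tilde B$, which can be chosen so that
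\begin{equation}\label{EMain}
\overline{k((z))}\otimes_{k[[z]]}\tilde B\;\cong\prod_{\chi\in\Irr(B)}\Mat_{\chi(1)}\big(\overline{k((z))}\big).
\end{equation}
}

Here $\Irr(B)$ is the set of ordinary irreducible characters of $B$. So the deformed algebra has the same matrix sizes as the block in characteristic zero.

\vspace{2mm}
\noindent
{\bf Corollary 1.}
{\em The conclusion of the Main Theorem holds for any connected reductive group over $\F_q$, provided that $\ell\nmid q$ is very good and satisfies {\rm (H3)}.}

\vspace{2mm}
\noindent
{\bf Corollary 2.}
{\em Let $G$ be $\mathrm{GU}_n(q)$, or let $q$ be even and $G$ be $\mathrm{Sp}_{2n}(q)$ or $\Omega^\pm_{2n}(q)$, with $n\geq 4$ in the last case. If $\ell$ is odd and does not divide $q$, then the group algebra $kG$ has a separable deformation.}

\vspace{2mm}

We do not treat $\ell=2$, bad primes, the Suzuki and Ree groups, or isolated blocks that are not unipotent.

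The closest earlier work is that of Eteve \cite{E3}. He describes the unipotent blocks of $\G(q)$ as the categorical trace of the automorphism $e^y\mapsto e^{q\phi(y)}$ acting on Soergel bimodules over the completed group algebra of $Y$, and then replaces $q$ by a variable. This description, recalled in Theorem~\ref{TEteve}, is our main input. His family does not itself solve the problem. Its parameter lies in the ring of integer-valued polynomials, and in characteristic $\ell$ the resulting categories are locally constant in $q\in\Z_\ell^\times$. We use (H2) to replace the multiplicative coordinates $e^y$ by additive ones. In these coordinates the Frobenius can be perturbed by any $W$-equivariant polynomial map, which gives continuous families in characteristic $\ell$. For a generic perturbation the trace splits into pieces indexed by twisted fixed points. Each piece is governed by a Levi subgroup at a transcendental value of $q$, and turns out to be separable.

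Passing from multiplicative to additive coordinates, and cutting by the idempotents of generalized eigenspaces, are techniques known for Hecke algebras from the work of Lusztig \cite{L2} and of Brundan and Kleshchev \cite{BK}. The coordinates in Lemma~\ref{LPerm} are a version for tori of the map of Bardsley and Richardson \cite{BaR}. The reduction in Lemma~\ref{LLocal} is of the kind used by Lusztig and Yun \cite{LY}.

In $\S$\ref{SPre} we define the categories to be deformed, and in $\S$\ref{SLoc} we describe their local structure. Flatness of the deformations is proved in $\S$\ref{SZero} by an argument in characteristic zero. Separability is proved in $\S$\ref{SEll}, which ends with the proof of the Main Theorem. The last two sections contain an example and the proofs of the corollaries.

\section{Preliminaries}\label{SPre}

Throughout, $\ell$ is odd, prime powers $q$ are prime to $\ell$, and coefficient rings $A$ are commutative noetherian $\Z_\ell$-algebras. We write $\cO$ for the ring of integers of a sufficiently large finite extension $K$ of $\Q_\ell$, with uniformizer $\pi$ and residue field $k_0$. Unless we say otherwise, $\G$ satisfies (H1)--(H3).

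\subsection{Additive coordinates}
Let $A[V]=\bigoplus_d A[V]_d$ be the symmetric algebra of $A\otimes Y$, so that $V(A)=\Hom(Y,A)$, and let $A[[V]]$ be its completion at the origin. Let $A[[e^Y]]$ be the completion of the group algebra $AY$ at the augmentation ideal.

\begin{Lemma}\label{LPerm}
\begin{itemize}
\item[(a)] There is a $W$-equivariant isomorphism of augmented algebras $\Z_\ell[[V]]\cong\Z_\ell[[e^Y]]$ sending $y\in Y$ to $e^y-1$ plus terms of higher order.
\item[(b)] For $H\leq W$, the formation of $V(A)^H$, $A[V]_d^H$ and $\Hom_H(Y,A[V]_d)$ commutes with every change of the ring $A$.
\item[(c)] If $\Omega$ is a field, the stabilizer in $W$ of a point of $V(\Omega)$ is a parabolic subgroup.
\end{itemize}
\end{Lemma}

\begin{proof}
By (H2) there are a finite $W$-set $\Sigma$ and equivariant maps $\iota:\Z_\ell\otimes Y\to\Z_\ell\Sigma$ and $p:\Z_\ell\Sigma\to\Z_\ell\otimes Y$ with $p\iota=1$. For (a), send $y$ to $\sum_{\sigma}\iota(y)_\sigma(e^{p(\sigma)}-1)$, where $\ell$-adic powers are defined by the binomial series.

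The summands of permutation lattices are closed under duals, tensor products and symmetric powers. The fixed points of a permutation module have a basis of orbit sums. This gives (b).

Let $H$ be the stabilizer of $x\in V(\Omega)$. The pointwise stabilizer $H'$ of $V(\Z_\ell)^H$ is parabolic, by the usual theory in characteristic zero. It contains $H$, and it fixes $x$ by (b). So $H=H'$.
\end{proof}

Suppose that $J\subseteq S$ and that $\psi\in W\phi$ permutes the simple coroots indexed by $J$. Then $(Y,W_J,\psi)$ defines a {\em Levi datum} $\G_{J,\psi}$, which again satisfies (H1)--(H3). For the last clause of (H3), note that if $\ell=3$ then all components of $\G$ are classical and not of type ${}^3\mathrm D_4$, so no power of $\psi$ induces a triality. If $\phi(J)=J$ we write $\G_J$ for $\G_{J,\phi}$.

\subsection{Tube categories}\label{STube}
Let $R$ be the completion of $A[V]$ at a $W$-stable ideal, possibly zero. For $s\in S$ let $B_s:=R\otimes_{R^s}R$. The category $\cS(R)$ of {\em Soergel bimodules} consists of the direct summands of finite direct sums of the bimodules $B_{\underline w}:=B_{s_1}\cdots B_{s_n}$, for words $\underline w=s_1\cdots s_n$ in $S$. Here juxtaposition denotes $\otimes_R$, and gradings are ignored.

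We use two standard facts about the case $R=\Z_\ell[V]$; see \cite{A,EW}. They apply because $W$ acts faithfully on $\F_\ell\otimes Y$ for odd $\ell$. First, there is a finite direct sum $\B$ of bimodules $B_{\underline w}$ such that each $B_{\underline w}$ is a summand of a sum of copies of $\B$. Second, the graded rank of $\Hom(B_{\underline v},B_{\underline w})$ is the same over $\F_\ell$ as over $\Q_\ell$, so this Hom-space commutes with every change of coefficients.

In general $R=R^s\oplus\alpha_s^\vee R^s$, and $R$ is flat over its dense subring $A[V]$. Hence
\begin{equation}\label{EHom}
\Hom_{\cS(R)}(B_{\underline v},B_{\underline w})=R\otimes_{\Z_\ell[V]}\Hom_{\cS(\Z_\ell[V])}(B_{\underline v},B_{\underline w}).
\end{equation}
This is a finitely generated left $R$-module.

Call a continuous $A$-algebra automorphism $F$ of $R$ {\em compatible} if $FwF^{-1}=\phi w\phi^{-1}$ for all $w\in W$. Transport of structure along $F$ is then a monoidal autoequivalence of $\cS(R)$ with $F(B_s)\cong B_{\phi(s)}$. For $M,N\in\cS(R)$ put
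\begin{equation}\label{ETube}
\cT(M,N):=\bigoplus_{B\in\cS(R)}\Hom(MB,F(B)N)\Big/\big\langle h\circ(1_M\otimes g)-(F(g)\otimes 1_N)\circ h\big\rangle,
\end{equation}
where $g:B\to B'$ and $h:MB'\to F(B)N$. The composite of $MB\to F(B)N$ and $NB'\to F(B')P$ is defined to be $MBB'\to F(B)NB'\to F(BB')P$. The {\em tube category} $\cT(R,F)$ is the idempotent completion of the resulting category. It is also known as the twisted horizontal trace \cite{BPW}.

The tube category is equivalent to the category of finitely generated projective modules over $T(R,F):=\cT(\B,\B)$. We call it flat, symmetric or separable over $A$ if this algebra is so.

Let $I$ be the ideal of $R^W$ generated by the elements $F(c)-c$ for $c\in R^W$. Taking $g=c\cdot 1_B$ in (\ref{ETube}) shows that $I$ annihilates $\cT(M,N)$. So (\ref{ETube}) can be computed in the quotient category $\cS(R)/I$. It is also enough to use $B=B'=\B$. In particular, if $R/IR$ is a finite $A$-module, then so is $T(R,F)$.

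\subsection{Unipotent blocks as tube categories}
Let $F_q$ be the automorphism $e^y\mapsto e^{q\phi(y)}$. The definitions above make sense for $\Z_\ell[[e^Y]]$ and $\Q_\ell[[e^Y]]$ even without (H2). For $\phi$-stable $J\subseteq J'\subseteq S$, the inclusion of categories of Soergel bimodules gives a functor $\iota_J^{J'}$ from the tube category of $\G_J$ to that of $\G_{J'}$.

\begin{Theorem}[\cite{E1,E2,E3}]\label{TEteve}
Assume only {\rm (H1)}.
\begin{itemize}
\item[(1)] The category $\cT(\Z_\ell[[e^Y]],F_q)$ is equivalent to the category of finitely generated projective modules over the sum of the unipotent blocks of $\Z_\ell\G(q)$.
\item[(2)] The category $\cT(\Q_\ell[[e^Y]],F_q)$ is equivalent to the category of finite dimensional unipotent $\Q_\ell\G(q)$-modules. The natural functor from the category in {\rm (1)} takes $P$ to the unipotent part of $\Q_\ell\otimes P$.
\item[(3)] These equivalences identify the functors $\iota_J^{J'}$ with Harish-Chandra induction, compatibly with transitivity.
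\end{itemize}
\end{Theorem}

The sources use the language of $\infty$-categories, so we indicate the translation. The trace of Frobenius on the free-monodromic Hecke category is the derived category of unipotent representations \cite{E1}; see also \cite{GRV,Z}. That Hecke category is the homotopy category of Soergel bimodules \cite{BeR}. Both statements are collected in \cite[$\S$1.1]{E3}. The Soergel bimodules map to the tilting representations of \cite{E2}, which are projective and generate. Morphisms between them in the trace are computed by a bar complex whose zeroth homology is (\ref{ETube}); compare \cite{GHW}. Part (3) is the functoriality of the trace: $\iota_J^{J'}$ becomes pull-push along the correspondence given by the parabolic subgroup \cite{E3,GRV}.

Using Lemma~\ref{LPerm}(a), we regard $F_q$ from now on as a compatible automorphism of $\Z_\ell[[V]]$. It fixes the origin and has linear part $q\phi$.

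\section{The local structure of tube categories}\label{SLoc}

\subsection{Base change}
Let $A$ be complete local, let $R=A[[V]]$, and let $F$ be a compatible automorphism such that $R/IR$ is finite over $A$. Let $A\to A'$ be a homomorphism, not necessarily local, to another complete local ring, for instance a field. The finite $A'$-algebra $A'\otimes_AR/IR$ is a quotient of $A'[V]$. Let $X$ be its set of maximal ideals, let $R'_x$ be the completion of $A'[V]$ at $x\in X$, and put $R':=\prod_{x\in X}R'_x$.

\begin{Lemma}\label{LBase}
The automorphism $F$ induces a compatible automorphism of $R'$, and $A'\otimes_AT(R,F)\cong T(R',F)$.
\end{Lemma}

\begin{proof}
Let $y_1,\dots,y_n$ be a basis of $Y$. By the Cayley--Hamilton and Weierstrass preparation theorems, $IR$ contains distinguished polynomials $g_i(y_i)$. If $\mathfrak g$ is the ideal that they generate in $A[V]$, then $R/\mathfrak g^mR=A[V]/\mathfrak g^m$ for all $m$.

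The $\mathfrak g$-adic completion of $A'[V]$ is a finite product of completions at maximal ideals. Its quotient by $I^m$ is $A'\otimes_AR/I^mR$. Completing it $I$-adically discards the factors that are not indexed by $X$. Thus $R'=\varprojlim A'\otimes_AR/I^mR$.

As $F(I)=I$, we get an action of $F$ on $R'$, and a homomorphism $R\to R'$ commuting with $W$ and $F$. By (\ref{EHom}), the induced monoidal functor identifies the Hom-spaces of $A'\otimes_A\cS(R)/I$ with those of $\cS(R')/I$. Both sides of the lemma are computed from this category by (\ref{ETube}).
\end{proof}

Invariants separate the $W$-orbits in $X$, and $F(c)\equiv c$ modulo $I$ for $c\in R^W$. So $F$ preserves each orbit, and $\cT(R',F)$ is a direct sum of categories indexed by the orbits.

\subsection{Reduction to stabilizers}
Assume further that the residue field $\Omega$ of $A'$ is algebraically closed, so that $X\subset V(\Omega)$. By Lemma~\ref{LPerm}(c), the stabilizer $W_x$ of $x\in X$ is the Weyl group of a root subsystem. We give this subsystem the induced positive system. If $x'$ lies in the orbit of $x$, exactly one $u\in W$ takes $x$ to $x'$ and positive roots of $W_x$ to positive roots. We call this element {\em minimal}.

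Choose in each orbit a point $x$ whose stabilizer is a standard parabolic subgroup $W_J$. Let $u$ be the minimal element taking $x$ to $F(x)$, and set
$$
F_x:=u^{-1}F,\qquad \psi:=u^{-1}\phi.
$$
By Lemma~\ref{LPerm}(b), translation by a $W_J$-fixed lift of $x$ identifies $R'_x$ with $A'[[V]]$. Then $F_x$ is a compatible automorphism of $R'_x$ for the Levi datum $\G_{J,\psi}$.

\begin{Lemma}\label{LLocal}
We have $\cT(R',F)\simeq\bigoplus_x\cT(R'_x,F_x)$, summing over the chosen points, where the summand for $x$ is formed for the datum $\G_{J,\psi}$.
\end{Lemma}

\begin{proof}
We may assume that $X$ is a single orbit. For $a,b\in X$, let $R_{b,a}$ be the $(R'_b,R'_a)$-bimodule $R'_b$, with right action through the minimal element taking $a$ to $b$. Products of minimal elements are minimal, so $R_{c,b}R_{b,a}=R_{c,a}$. Also $F(R_{b,a})=R_{F(b),F(a)}$.

Let $s\in S$. If $sa\neq a$, then $s$ is minimal, because it permutes the positive roots other than $\alpha_s$. In this case $B_sR_{a,a}\cong R_{a,a}\oplus R_{sa,a}$. If $sa=a$, then $s$ is a simple reflection of $W_a$, and $B_sR_{a,a}$ is the corresponding generating bimodule for $(R'_a,W_a)$. It follows that every $R_{b,a}$ belongs to $\cS(R')$, and that the objects of $\cS(R')$ are the direct sums of bimodules
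$$
Z=R_{b,x}MR_{x,a},\qquad M\in\cS(R'_x).
$$

The identity of $Z$ in the tube category is represented by $B=R'=\bigoplus_cR_{c,c}$. So it is a sum of maps $ZR_{c,c}\to R_{F(c),F(c)}Z$, and these all vanish unless $b=F(a)$. If $b=F(a)$, the identification $ZR_{a,x}=F(R_{a,x})R_{F(x),x}M$ gives an isomorphism $Z\cong R_{F(x),x}M$ in the tube category. Its inverse is defined in the same way using $R_{x,a}$.

Finally, only bimodules $B\in\cS(R'_x)$ contribute to (\ref{ETube}) for two objects of the latter form. For such $B$ we have
$$
\Hom(R_{F(x),x}MB,\;F(B)R_{F(x),x}N)=\Hom(MB,F_x(B)N),
$$
compatibly with the relations and with composition.
\end{proof}

\subsection{Linear automorphisms}
Let
$$
C(A):=\{L\in\End_A(A\otimes Y)\mid Lw=\phi w\phi^{-1}L\text{ for all }w\in W\}.
$$
By Lemma~\ref{LPerm}(b), $C$ is an affine space over $\Z_\ell$. We extend $L\in C(A)$ to an algebra endomorphism of $A[V]$ and of $A[[V]]$. Let $r$ be the order of $\phi$. Call $L$ {\em non-resonant} if it is invertible and the operators
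\begin{align*}
L^r-1&\quad\text{on }A[V]_d&&(d\geq1),\\
h\mapsto L^rh-hL^r&\quad\text{on }\Hom(Y,A[V]_d)&&(d\geq 2)
\end{align*}
are bijective. For example, $t\phi$ is non-resonant if $t$ and all $t^m-1$, $m\geq1$, are units. Over a local ring, non-resonance can be checked over the residue field.

For non-resonant $L$ put $\cT_L:=\cT(A[[V]],L)$. Here $I$ is generated by all invariants of positive degree. So $\cT_L$ has finite Hom-spaces over $A$, it coincides with $\cT(A[V],L)$, and its formation commutes with every base change.

\begin{Lemma}\label{LLin}
Let $F$ be a compatible automorphism of $A[[V]]$ that fixes the origin and has non-resonant linear part $L$. There is a unique automorphism $\theta$ fixing the origin, with linear part $1$, such that $\theta^{-1}F\theta=L$. It commutes with $W$. Hence $\cT(A[[V]],F)\simeq\cT_L$.
\end{Lemma}

\begin{proof}
This is Poincar\'e's argument. By non-resonance, the equation $F^r\theta=\theta L^r$ can be solved uniquely for $\theta$, degree by degree. Suppose that $g$ fixes the origin, commutes with $F^r$, and has linear part $g_1$. Then $g\theta g_1^{-1}$ is another solution, so $g\theta=\theta g_1$. Apply this to $g=F$ and to $g\in W$.
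\end{proof}

\section{Flatness}\label{SZero}

\subsection{Linear families in characteristic zero}
Over a $\Q$-algebra, hypothesis (H2) is not needed to define $\cT_L$ or to change its base. We will use the following observation. Let $A'$ be complete local with residue field $\bar K$, and let $T$ be a finite $A'$-algebra whose closed fibre is semisimple with $m$ simple modules. Lifting matrix units gives
\begin{equation}\label{ELift}
T\cong\prod_{i=1}^m\Mat_{n_i}(A'/\mathfrak a_i)
\end{equation}
for some ideals $\mathfrak a_i$.

Let $U$ be the principal ideal domain obtained from $\bar K[t]$ by inverting $t$ and all $t^m-1$. In the coordinates $\log e^y$ the automorphism $F_q$ is linear. So by Theorem~\ref{TEteve}(2), the fibre at $t=q$ of the $U$-linear category $\cT_{t\phi}$ is the category of unipotent $\bar K\G(q)$-modules.

\begin{Lemma}\label{LFlat}
Let $A'=\bar K[[s_1,\dots,s_N]]$, and let $L\in C(A')$ reduce to $q\phi$ at $s=0$. Then $\cT_L$ is flat over $A'$.
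\end{Lemma}

\begin{proof}
First consider $\cT_{t\phi}$ over $U$. Its fibre at each prime power $q$ is semisimple, and the number $m$ of simple objects does not depend on $q$ \cite[Theorem 4.23]{L1}. The family is flat at all but finitely many $q$. Applying (\ref{ELift}) at one of these shows that the geometric generic fibre is semisimple with $m$ simple objects. Applying (\ref{ELift}) at an arbitrary $q$ now shows that all the $\mathfrak a_i$ are zero. So the family is flat at every $q$. This argument uses only (H1).

In general write $\bar K\otimes Y=Y_0\oplus Y_1\oplus\dots\oplus Y_a$, where $Y_0$ is the space of $W$-invariants and the other summands correspond to the $\phi$-orbits on the components of the root system. The map $L\phi^{-1}$ preserves $Y_0$, and acts on the reflection representation of each component by a scalar congruent to $1$. We conjugate $L$ by a map that is scalar on each component, extracting a root of the product of the scalars in each orbit. This reduces us to the case where $L=t_i\phi$ on $Y_i$ for $i\geq1$, with $t_i\in A'$ and $t_i(0)=q$.

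The bimodules $B_{\underline w}$ are external tensor products of bimodules for the $Y_i$, and the same holds for their Hom-spaces. So the spaces (\ref{ETube}) are also tensor products. The factor for $Y_0$ is $A'$, since $L-1$ is invertible on $A'\otimes Y_0$. Each other factor is a base change of the family over $U$ for an adjoint datum, which is flat at $q$.
\end{proof}

\subsection{Deformations of Frobenius}

\begin{Theorem}\label{TFlat}
Let $A=\cO[[s_1,\dots,s_N]]$ and $R=A[[V]]$. Let $F$ be a compatible automorphism of $R$ that reduces to $F_q$ at $s=0$. Then $R/IR$ is finite over $A$, and $T:=T(R,F)$ is a symmetric $A$-algebra, free of finite rank.
\end{Theorem}

\begin{proof}
Let $\p$ be a prime of $R$ containing $I$ and the maximal ideal of $A$. The natural map from $R$ to the residue field at $\p$ agrees on $R^W$ with its composite with $F$. So the two maps differ by some $w\in W$. Therefore $R/\p$ is a quotient of the group algebra over $k_0$ of the finite group $(\Z_\ell\otimes Y)/(q\phi-w)(\Z_\ell\otimes Y)$. It follows that $R/IR$ is finite over $A$.

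By Lemma~\ref{LBase} and Theorem~\ref{TEteve}(1), $T/(s)$ is Morita equivalent to the sum of the unipotent blocks of $\cO\G(q)$. So it is free over $\cO$, say of rank $n_0$, and $T$ is generated over $A$ by $n_0$ elements. To prove freeness it is enough to show that $A'\otimes_AT$ is flat over $A'=\bar K[[s_1,\dots,s_N]]$, for then $T$ has generic rank $n_0$.

By Lemmas~\ref{LBase} and \ref{LLocal}, we need only consider one summand $\cT(R'_x,F_x)$. The functions $\log(e^y/e^y(x))$, $y\in Y$, give $W_J$-equivariant coordinates on $R'_x$. In these coordinates $F_x$ reduces at $s=0$ to the linear map $q\psi$. Now $F_x$ preserves the formal subspace $V^{W_J}$, and $1$ is not an eigenvalue of $q\psi$. By the implicit function theorem, $F_x$ has a fixed $A'$-point in $V^{W_J}$. Translating this point to the origin, and applying Lemma~\ref{LLin}, we get $\cT(R'_x,F_x)\simeq\cT_L$ with $L(0)=q\psi$. This is flat by Lemma~\ref{LFlat}.

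Let $m$ be the number of ordinary irreducible characters in the unipotent blocks. The closed fibre of $T/[T,T]$ has dimension $m$, by Morita invariance. The generic fibre has dimension $m$ by (\ref{ELift}). So $T/[T,T]$ is free. Hence a symmetrizing form on $k_0\otimes_AT$ lifts to a trace on $T$, which is non-degenerate by Nakayama's lemma.
\end{proof}

\section{Separability}\label{SEll}

\subsection{A transcendental value of $q$}
We recall some Harish-Chandra theory from \cite{HL1} and \cite[Chapter 8]{L1}. Let $J$ be $\phi$-stable and let $\lambda$ be a cuspidal unipotent character of $\G_J(q)$. The endomorphism algebra of the module induced from $\lambda$ is the Iwahori--Hecke algebra of a finite Weyl group $W'$. Its generators $T_i$ are indexed by the $\phi$-orbits $i$ on $S\setminus J$, and they satisfy
\begin{equation}\label{EQuad}
(T_i-q^{c_i})(T_i+1)=0.
\end{equation}
The group $W'$ and the integers $c_i>0$ depend only on $\G$ and $J$. The operator $T_i$ is induced from $\G_{J\cup i}(q)$, where its eigenspaces are the two irreducible constituents of the induced module.

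Under (H3), the prime $\ell$ is good for $W'$. Indeed, a classical component of $\G$ other than ${}^3\mathrm D_4$ contributes only classical components to $W'$, and $W'$ has a component $\mathrm E_8$ only if $W$ does.

\begin{Theorem}\label{TSep}
Over the field $\F_\ell(t)$, the category $\cT_{t\phi}$ is separable.
\end{Theorem}

\begin{proof}
Choose an auxiliary prime $q_0\equiv1\pmod\ell$. Let $A=\cO[[s]]$, and let $F$ be the composite of $F_{q_0}$ with the scaling $y\mapsto(1+s)y$. Then $F$ fixes the origin and has linear part $t\phi$, where $t=q_0(1+s)$.

Let $A^\flat$ be the ring obtained from $A$ by inverting all $t^m-1$. It embeds in $K[[s]]$. It also embeds in the completion $\cA$ of the discrete valuation ring $A_{(\pi)}$. The image of $t$ in the residue field $k_0((s))$ of $\cA$ is transcendental over $\F_\ell$. So it suffices to prove that
$$
E:=T(\cA[[V]],t\phi)
$$
is a product of matrix algebras over $\cA$.

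\subsubsection*{Step 1: two specializations}
The origin is a $W$-orbit. So by Lemmas~\ref{LBase} and \ref{LLin}, $E$ is a direct factor of $\cA\otimes_AT(A[[V]],F)$. By Theorem~\ref{TFlat}, $E$ is free and symmetric over $\cA$.

For each $\phi$-stable $J$, Lemma~\ref{LLin} gives a functor
$$
\Theta:\cT(A[[V]],F)\longrightarrow\cT(A^\flat[[V]],t\phi)
$$
between the categories for $\G_J$. These functors commute with the $\iota_J^{J'}$, since they all use the same $\theta$. As $A$ is complete, projective modules in the unipotent blocks of $\cO\G_J(q_0)$, and direct sum decompositions of them, lift to the source of $\Theta$.

Over $K[[s]]$ the target of $\Theta$ is flat by Lemma~\ref{LFlat}, with split semisimple closed fibre. So its generic fibre is split semisimple, with simple objects indexed by the unipotent characters of $\G_J(q_0)$. If $\tilde P$ lifts $P$, then by Theorem~\ref{TEteve}(2) the generic fibre of $\Theta(\tilde P)$ has the same multiplicities as the unipotent part of $K\otimes P$.

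\subsubsection*{Step 2: cuspidal objects}
Let $\lambda$ be a cuspidal unipotent character of $\G_J(q_0)$. Since $q_0\equiv1\pmod\ell$ and (H3) holds, $\lambda$ has central $\ell$-defect \cite[Proposition 4.3]{CE1}. So $\lambda$ is irreducible modulo $\ell$. The other characters in its block are non-trivial on the centre, hence not unipotent. Let $N$ be a lattice affording $\lambda$, and let $P$ be its projective cover. The unipotent part of $K\otimes P$ is then $\lambda$. Put $M:=\Theta(\tilde P)$. Its generic fibre is simple.

\subsubsection*{Step 3: rank one}
Let $i$ be a $\phi$-orbit on $S\setminus J$. Let $N_i$ and $P_i$ be the modules obtained from $N$ and $P$ by Harish-Chandra induction to $\G_{J\cup i}(q_0)$.

All lattices affording $\lambda$ are isomorphic, so the standard intertwining operator on $N_i$ is defined over $\cO$. It is invertible over $\cO$ by \cite{HL2}, and it is a scalar multiple of $T_i$. By (\ref{EQuad}), its two eigenvalues are units with ratio $-q_0^{c_i}\equiv-1\pmod\ell$. As $\ell$ is odd, $N_i$ is the direct sum of two lattices with irreducible characters.

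Now $N_i$ is the image of $P_i$ in the unipotent part of $K\otimes P_i$, and $P_i$ is projective. So $\End(P_i)$ maps onto $\End(N_i)$, and the decomposition lifts to $P_i$. By Step 1 we obtain an idempotent in $\End(\iota_J^{J\cup i}M)$ that generically projects onto one of the two simple constituents. Let $e_i$ be its image in $\End(\iota_J^SM)$.

\subsubsection*{Step 4: the Hecke relations}
We claim that, after replacing some of the $e_i$ by $1-e_i$, the elements
$$
T_i:=t^{c_i}e_i-(1-e_i)
$$
identify the generic fibre of $\End(\iota_J^SM)$ with the Hecke algebra of $W'$ with parameters $t^{c_i}$.

This statement depends only on the isomorphism class of the generic fibre of $M$, and can be checked over an algebraically closed field. So we may replace $M$ and the $e_i$ by an object and idempotents defined over $\overline{K(t)}$. These are defined over a curve mapping dominantly to the $t$-line, on which all the algebras involved are products of matrix algebras. This curve has points above infinitely many prime powers $q$.

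At each such point, $M$ specializes to an irreducible unipotent representation of $\G_J(q)$. It is cuspidal, because cuspidality is the vanishing of $\Hom(\iota_{J'}^J\B,M)$ for all $\phi$-stable $J'\subsetneq J$, and these spaces have constant rank. By Theorem~\ref{TEteve}(3) and (\ref{EQuad}), for some choice between each $e_i$ and $1-e_i$, the $T_i$ satisfy the braid relations at this point and the $T_w$ form a basis. There are finitely many choices, so one of them works at infinitely many points. It therefore works generically, proving the claim.

\subsubsection*{Step 5: conclusion}
Let $H$ be the Hecke algebra of $W'$ over $\cA$ with parameters $t^{c_i}$. Since $\ell$ is odd, $t$ is a square in $A$, so $H$ is generically split. Its Schur elements are Laurent polynomials in $t^{1/2}$ with integer coefficients. Their lowest coefficients are prime to $\ell$, because $\ell$ is good for $W'$; see \cite[$\S$9.3]{GP} and \cite[$\S$1.5]{GJ}. As $t$ is transcendental modulo $\pi$, the Schur elements are units in $\cA$. Hence $H$ is a product of matrix algebras over $\cA$.

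The $T_i$ are defined over $\cA$, so by Step 4 the algebra $H$ acts on $\iota_J^SM$ over $\cA$. Therefore this object is a direct sum of objects with simple generic fibres. Every unipotent character lies in some Harish-Chandra series. So for each simple module of the generic fibre of $E$, there is an idempotent $\varepsilon\in E$ which acts non-trivially on it and satisfies $\varepsilon E\varepsilon=\cA$.

The projective module $(E/\pi E)\varepsilon$ has a one-dimensional endomorphism algebra. Its head and socle are isomorphic, because $E/\pi E$ is symmetric. So it is simple, and its block is a matrix algebra. This block lifts to a direct factor of $E$ that is a matrix algebra over $\cA$. These factors account for the whole generic fibre, so their product is $E$.
\end{proof}

\begin{Lemma}\label{LGen}
Let $\Omega$ be a field of characteristic $\ell$, and let $L\in C(\Omega)$ lie over the generic point of $C_{\F_\ell}$. Then $L$ is non-resonant and $\cT_L$ is separable.
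\end{Lemma}

\begin{proof}
Let $A$ be the local ring of $C_{\F_\ell}$ at the generic point of the line $\{t\phi\}$. The tautological element of $C(A)$ is non-resonant. Its tube algebra is finite over $A$ and has separable closed fibre by Theorem~\ref{TSep}. So it is separable over $A$ \cite[Theorem II.7.1]{DI}. Now change base along $A\to\Omega$.
\end{proof}

\subsection{The generic perturbation of Frobenius}\label{SPert}
Fix $q$. Let $D:=3|W|^2+1$, and let $f_1,\dots,f_N$ be a basis of $\Hom_W(Y,\Z_\ell[V]_{\leq D})$. Let $A=\cO[[s_1,\dots,s_N]]$, and define a compatible automorphism of $R=A[[V]]$ by
\begin{equation}\label{EPert}
F(y):=F_q(y)+\sum_{j=1}^Ns_jf_j(\phi y)\qquad(y\in Y).
\end{equation}

\begin{Lemma}\label{LJet}
Let $\Omega$ be a field and let $x\in V(\Omega)$, with maximal ideal $\m_x$. Then the images of $f_1,\dots,f_N$ span $\Hom_{W_x}(Y,\Omega[V]/\m_x^2)$.
\end{Lemma}

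\begin{proof}
A given element of this space lifts uniquely to a $W_x$-equivariant map $a:Y\to\Omega[V]_{\leq1}$. For each $x'\neq x$ in the orbit of $x$, choose an affine function $\mu$ with $\mu(x)=1$ and $\mu(x')=0$. Let $g$ be the product of all the polynomials $3\mu^2-2\mu^3$ and of their translates under $W_x$. Then $g$ is $W_x$-invariant, $g\equiv1$ modulo $\m_x^2$, and $g\in\m_{x'}^2$ for each $x'$. The map
$$
y\mapsto\sum_{w\in W/W_x}w\big(g\cdot a(w^{-1}y)\big)
$$
is $W$-equivariant, has degree at most $D$, and agrees with $a$ modulo $\m_x^2$. By Lemma~\ref{LPerm}(b) it is a linear combination of the $f_j$.
\end{proof}

\begin{Theorem}\label{TGen}
Let $\Omega$ be an algebraic closure of the field of fractions of $A/\pi A$. Then $\Omega\otimes_AT(R,F)$ is semisimple.
\end{Theorem}

\begin{proof}
By Lemmas~\ref{LBase} and \ref{LLocal}, it is enough to consider one summand $\cT(R'_x,F_x)$, with its Levi datum $\G_{J,\psi}$. In this proof $C$ refers to that datum. Let $L\in C(\Omega)$ be the linear part of $F_x$ at $x$. By Lemmas~\ref{LLin} and \ref{LGen}, we need only show that no non-zero polynomial function $h$ on $C_{\F_\ell}$ vanishes at $L$. Suppose that $h(L)=0$.

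Let $n=\dim V$ and $m=\dim V^{W_J}$. Evaluation at $x$ is a homomorphism $k_0[[s,V]]\to\Omega$; let $\q$ be its kernel. The quotient by $\q$ contains $k_0[[s]]$ and is finite over it. So $\q$ has height $n$.

Let $\p:=\q\cap k_0[[V]]$, with residue field $\kappa$. As $x\in V^{W_J}$, the height of $\p$ is at least $n-m$. By (\ref{EPert}),
$$
F_x(y)=u^{-1}F_q(y)+\sum_js_jf_j(\psi y).
$$
The value and first derivatives at $x$ of the power series $u^{-1}F_q(y)$ lie in $\kappa$. So taking the value and the linear part at $x$ of the right hand side, with the $s_j$ regarded as variables, defines an affine linear map
$$
\mathbb A^N_\kappa\longrightarrow V^{W_J}_\kappa\times C_\kappa.
$$
It is surjective by Lemma~\ref{LJet}. The preimage of $\{x\}\times\{h=0\}$ therefore has codimension at least $m+1$. This preimage contains the $\Omega$-point $(s_1,\dots,s_N)$.

It follows that the prime $\q\cap k_0[[V]][s]$ has height at least $(n-m)+(m+1)$. The extension $k_0[[V]][s]\subset k_0[[s,V]]$ is flat, so going down shows that $\q$ has height at least $n+1$. This is a contradiction.
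\end{proof}

\subsection{Proof of the Main Theorem}
Keep the notation of $\S$\ref{SPert}, and let $T:=T(R,F)$. It is free over $A$ by Theorem~\ref{TFlat}. Let $B_\cO$ be the block of $\cO\G(q)$ corresponding to $B$. By Theorem~\ref{TEteve}(1), $B_\cO$ is the endomorphism algebra of a finitely generated projective $T/(s)$-module. Lift this module to a projective $T$-module, and let $B_A$ be the endomorphism algebra of the lift. Then $B_A$ is free over $A$, and $B_A/(s)\cong B_\cO$.

Let $\mathcal D\subseteq\Spec A$ be the set of points at which the fibre of $B_A$ is separable. This set is open, and over it $B_A$ is \'etale locally a product of matrix algebras. It is connected, since $A$ is a domain. So all geometric fibres over $\mathcal D$ have the same matrix sizes. By Maschke's theorem $\mathcal D$ contains the prime $(s_1,\dots,s_N)$, where these sizes are the degrees $\chi(1)$ for $\chi\in\Irr(B)$. By Theorem~\ref{TGen} it also contains $(\pi)$. Hence there is a non-zero $\delta\in k_0[[s]]$ such that every point of $\Spec k_0[[s]]$ at which $\delta$ does not vanish lies in $\mathcal D$.

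Choose positive integer weights $a_1,\dots,a_N$ for which $\delta$ has a unique monomial of least weight. The homomorphism $A\to k[[z]]$ with $s_j\mapsto z^{a_j}$ does not kill $\delta$. So $\tilde B:=k[[z]]\otimes_AB_A$ is a separable deformation of $B$ satisfying (\ref{EMain}). \qed

\section{Example: the group $\mathrm{PGL}_2(q)$}\label{SEx}

Suppose that $\ell^v>1$ is the exact power of $\ell$ dividing $q-1$. Let $\omega$ generate $Y$. We may take the additive coordinate $y=(e^\omega-e^{-\omega})/2$, on which $W$ acts by a sign. A single parameter is enough here: put $F(y)=F_q(y)+zy$, and work over $k[[z]]$.

The series $F(y)+y$ is $y$ times a unit. The series $F(y)-y$ is, up to a unit, $y$ times an Eisenstein polynomial of degree $\ell^v-1$. This polynomial is separable because its degree is prime to $\ell$. So over $\overline{k((z))}$ the set $X$ consists of the origin and $(\ell^v-1)/2$ free orbits of simple zeros.

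By Lemma~\ref{LLocal}, each free orbit contributes one matrix algebra. These correspond to the exceptional characters of the principal block, of degree $q+1$. The origin contributes $\cT_{t}$ with $t=q+z$. This has two simple objects, corresponding to the trivial and Steinberg characters.

\section{Other centres and other blocks}\label{SCor}

\subsection{Proof of Corollary 1}
We first check (H2) for an adjoint datum when $\ell$ is very good. We may assume that the root system is irreducible, of rank $m$. Then $\Z_\ell\otimes Y$ is spanned by the coroots. Let $\Sigma$ be a $W$-orbit in this lattice, and consider the equivariant maps
$$
\Z_\ell\otimes Y\to\Z_\ell\Sigma,\quad y\mapsto\sum_{\mu\in\Sigma}(y,\mu)[\mu],\qquad\qquad
\Z_\ell\Sigma\to\Z_\ell\otimes Y,\quad[\mu]\mapsto\mu,
$$
where $(.,.)$ is the standard invariant form. Their composite is the scalar $c=|\Sigma|(\mu,\mu)/m$.

In type $\mathrm A_m$, take the weights of the natural representation, so that $c=1$. In types B, C and D, take $\Sigma=\{\pm\varepsilon_i\}$, so that $c=2$. In types $\mathrm G_2$, $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$, $\mathrm E_8$, take the short coroots, normalized by $(\mu,\mu)=2$. This gives $c=6,12,24,36,60$, respectively. In each case $c$ is a unit, so (H2) holds.

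Now let $\mathbf G$ be any connected reductive group over $\F_q$ for which $\ell$ is very good. By \cite[Theorem 17.7]{CE2}, the sum of its unipotent blocks over $\cO$ is isomorphic to the corresponding algebra for $Z(\mathbf G)^\circ\times\mathbf G_{\mathrm{ad}}$. The latter group satisfies (H1) and (H2), so the Main Theorem applies. \qed

\subsection{Proof of Corollary 2}
Each group in the statement is isomorphic to $\G(q)$ for a datum satisfying (H1)--(H3). For $\mathrm{GU}_n(q)$ the lattice $Y$ is itself a permutation lattice. In the other cases we take the adjoint datum.

Every block is attached to a semisimple $\ell'$-element of the dual group, and in these cases its centralizer is a Levi subgroup. This is clear in type A. In the other cases it holds because the dual group is simply connected of classical type and the element has odd order. By the theorem of Bonnaf\'e and Rouquier \cite{BoR}, followed by a twist by a linear character, the block is Morita equivalent to a unipotent block of some $\G_{J,\psi}(q)$.

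The Main Theorem applies to $\G_{J,\psi}$. Having a separable deformation is invariant under Morita equivalence, because projective generators lift over $k[[z]]$. So every block of $kG$ has a separable deformation, and their product is one for $kG$. \qed

\end{document}
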